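\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\el}{\mathfrak l}
\newcommand{\Fscr}{\mathcal F}
\newcommand{\udim}{\underline{\dim}\,}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{corollarys}[lemmas]{Corollary}
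\theoremstyle{definition}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}

\title[Indecomposable representations and current algebras]
{Indecomposable representations of quivers and species and current Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every symmetrizable Cartan matrix we attach a graded Lie algebra, given by
generators and relations, which computes all coefficients of the Kac
polynomials. For a quiver without loops we deduce that every coefficient of the
Kac polynomial of a root is strictly positive. For species, where Kac's
positivity conjecture is false as it stands, we prove a normalized form of it
for all dimension vectors. We also prove the unnormalized form under two
arithmetic hypotheses, neither of which can be removed.
\end{abstract}
\maketitle

\section{Introduction}
Let $Q$ be a finite quiver without loops, $I$ its set of vertices,
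$C=(c_{ij})$ its Cartan matrix and $\g$ the corresponding Kac-Moody Lie algebra.
For $0\neq\alpha\in\NN^I$ write $a_\alpha(q)$ for the number of isomorphism
classes of absolutely indecomposable $\FF_q$-representations of dimension vector
$\alpha$. By the work of Kac \cite{Kac83} this is a polynomial in $q$, and it is
non-zero exactly when $\alpha$ is a root. In that case it depends only on the
Weyl group orbit of $\alpha$, and its degree is
\[
\delta(\alpha)=1-\tfrac12\sum_{i,j}c_{ij}\alpha_i\alpha_j .
\]
Kac proposed the following two statements.
\begin{conjA} The coefficients of $a_\alpha(q)$ are non-negative.
\end{conjA}
\begin{conjB} $a_\alpha(0)=\dim\g_\alpha$.
\end{conjB}
Crawley-Boevey and Van den Bergh \cite{CBVdB} proved both for indivisible
$\alpha$. The general case of B is due to Hausel \cite{Hausel}, and that of A to
Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. Later Davison, Hennecart
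and Schlegel Mejia \cite{DHSM} proved a conjecture of Bozec and Schiffmann
\cite{BS}, which realizes $a_\alpha(q)$ as a graded root multiplicity of a
generalized Kac-Moody algebra. The generators of that algebra are the
intersection cohomology groups of singular quiver varieties. Recently Jindal and
Negu\c t \cite{JN} expressed the coefficients through spaces of polynomials,
and Davison and Hennecart \cite{DH} showed that the underlying BPS cohomology is
generated by tautological classes.

We go beyond these results in two directions. The first is that no coefficient
can vanish.
\begin{theorem}\label{thm:strict}
If $\alpha$ is a positive root of $Q$, then the coefficient of $q^k$ in
$a_\alpha(q)$ is strictly positive for every $0\le k\le\delta(\alpha)$.
\end{theorem}
For indivisible $\alpha$ this can be read off from \cite{CBVdB}, where the
coefficients appear as the even Betti numbers of a projective variety of
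dimension $\delta(\alpha)$. That argument is not available for divisible roots.

The second direction is the passage to all symmetrizable Kac-Moody algebras.
Let $C$ now be a generalized Cartan matrix, and let $d=(d_i)$ be positive
integers with $d_ic_{ij}=d_jc_{ji}$. Put $r=\lcm_i d_i$. A \emph{species} of type
$(C,d)$ over $\FF_q$ consists of the fields $K_i=\FF_{q^{d_i}}$ and, for
$i\ne j$, of $K_j$-$K_i$-bimodules $T_{ji}$ with central $\FF_q$-action such that
\[
\dim_{\FF_q}T_{ij}+\dim_{\FF_q}T_{ji}=-d_ic_{ij}.
\]
A representation $V$ consists of finite dimensional $K_i$-spaces $V_i$ and
$K_j$-linear maps $T_{ji}\otimes_{K_i}V_i\to V_j$. Its dimension vector is
$(\dim_{K_i}V_i)_i$. Quivers are the case $r=1$.

Fei \cite{Fei} has recently proved Conjecture B for species, with the number of
all indecomposables in place of $a_\alpha(q)$. He also points out that the
counting polynomials of a species can have negative coefficients. We will see
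that Conjecture A becomes true once the indecomposables are suitably weighted.
Let $\Ind(\alpha)$ be the set of isomorphism classes of indecomposables of
dimension vector $\alpha$, and for $V\in\Ind(\alpha)$ let $\kappa(V)$ be the
order of the field $\End(V)/\rad\End(V)$. We check in \S\ref{sec:count} that there
are unique rational functions $b_\alpha(q)$, depending only on $(C,d)$, such that
\begin{equation}\label{eq:defb}
\sum_{n\mid\alpha}\frac{b_{\alpha/n}(q^n)}{n(q^{nr}-1)}
=\sum_{n\mid\alpha}\ \sum_{V\in\Ind(\alpha/n)}\frac1{n(\kappa(V)^n-1)}
\end{equation}
for every species of type $(C,d)$ over every $\FF_q$. For indivisible $\alpha$
this says
\[
b_\alpha(q)=\sum_{V\in\Ind(\alpha)}\frac{q^r-1}{\kappa(V)-1}.
\]
\emph{For a quiver we have $b_\alpha=a_\alpha$ for all $\alpha$.} We denote the
standard basis of $\ZZ^I$ by $(\epsilon_i)$.
\begin{theorem}\label{thm:main}
The following hold for every $(C,d)$ and every $0\ne\alpha\in\NN^I$.
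\begin{enumerate}
\item $b_\alpha(q)\in\NN[q]$ and $b_\alpha(0)=\dim\g_\alpha$.
\item $b_{\alpha+\epsilon_i}(q)-q^{kd_i}b_\alpha(q)\in\NN[q]$ whenever
$0\le k<-\sum_jc_{ij}\alpha_j$.
\item If $b'_\alpha$ belongs to $(C',d)$, where $c'_{ij}\le c_{ij}$ for all
$i,j$, then $b'_\alpha(q)-b_\alpha(q)\in\NN[q]$.
\end{enumerate}
\end{theorem}
The value of $b_\alpha(0)$ is not new. Putting $q=0$ in \eqref{eq:defb}, which is
allowed by \cite[Theorem B]{Fei}, shows that it is equivalent to
\cite[Theorem C]{Fei}. We give an independent proof.

Without any weights we obtain the following result. For $r=1$ it is the theorem
of \cite{CBVdB}.
\begin{theorem}\label{thm:literal}
Assume that $r=p^s$ with $p$ prime and $s\ge0$, and that
$\gcd_i(d_i\alpha_i)=1$. Then the number of absolutely indecomposable
representations of dimension vector $\alpha$ of a species of type $(C,d)$ is a
polynomial in $\NN[q]$ with constant term $\dim\g_\alpha$.

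For every $r$ which is not a prime power there is a counterexample to
positivity with $\gcd_i(d_i\alpha_i)=1$. For every $r>1$ there is one with
$\gcd_i(d_i\alpha_i)>1$.
\end{theorem}

All three theorems come from a Lie theoretic description of the entire
polynomial $b_\alpha(q)$. Fix a total order on $I$. For $i\ne j$ put
$l_{ij}=\lcm(d_i,d_j)$ and $m_{ij}=-d_ic_{ij}/l_{ij}\in\NN$. For $i<j$ put
\[
\zeta_{ij}(x,y)=\zeta_{ji}(y,x)=\bigl(x^{l_{ij}/d_i}-y^{l_{ij}/d_j}\bigr)^{m_{ij}} .
\]
For $i\neq j$ and $k\ge1$ we form the divided difference
\[
\zeta^{(k)}_{ij}(x_1,\dots,x_k;y)=
\sum_{a=1}^k\frac{\zeta_{ij}(x_a,y)}{\prod_{b\ne a}(x_a-x_b)} .
\]
It is a polynomial, equal to $\pm1$ for $k=1-c_{ij}$ and to $0$ for larger $k$.
Let $\el$ be the complex Lie algebra with generators $e_{i,n}$ ($i\in I$,
$n\in\ZZ$) and the following relations, written in terms of
$e_i(x)=\sum_ne_{i,n}x^{-n-1}$:
\begin{gather}
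[e_i(x_1),e_i(x_2)]=0,\label{eq:R1}\\
\zeta^{(k)}_{ij}(x_1,\dots,x_k;y)\,\ad e_i(x_1)\cdots\ad e_i(x_k)\,e_j(y)=0
\qquad(i\ne j,\ k\ge1).\label{eq:R2}
\end{gather}
The relations \eqref{eq:R2} interpolate between a locality relation ($k=1$) and
the Serre relation ($k=1-c_{ij}$). For quivers they are modelled on the
relations of the Weyl modules for $\mathfrak{sl}_2[t]$ \cite{CP}. Give $e_{i,n}$
weight $\epsilon_i$ and degree $nd_i$, and let $\el^+$ be the subalgebra generated
by the $e_{i,n}$ with $n\ge0$. We prove in Section \ref{sec:formula} that
\begin{equation}\label{eq:main}
b_\alpha(q)=(1-q^r)\sum_{n\ge0}\dim\el^+_{\alpha,n}\,q^n .
\end{equation}
The degree zero part of $\el^+$ turns out to be the positive part of $\g$. So
\eqref{eq:main} extends Conjecture B from the constant term to all coefficients.

Here is an outline of the proof. The numbers $b_\alpha(q)$ are encoded in a sum
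over multipartitions, which for quivers is Hua's formula \cite{Hua}. We show that
this sum is the character of the vacuum module $M=U(\el)/U(\el)\el^+$. To do so we
identify the dual of $M$ with a space of rational functions, which we filter by
restriction to diagonals. The PBW-theorem then gives the character of
$\el/\el^+$. Finally, each $\el^+_\alpha$ is free over a polynomial ring in one
derivation of degree $r$, and this gives positivity. No cohomology is used, and
the argument does not depend on the earlier proofs of Conjectures A and B.

Two of these steps are borrowed. The filtration by diagonals is due to Feigin and
Stoyanovsky \cite{FS}. For arbitrary quivers, deformed versions of our function
spaces occur as shuffle algebras in \cite{JN} and in the work of Muthiah and
Weekes \cite{MW}, who identify their Hilbert series with Hua's formula. The idea
of deducing positivity from the PBW-theorem for a vacuum module is taken from
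Dotsenko and Mozgovoy \cite{DM}, who applied it to the Donaldson-Thomas invariants
of symmetric quivers. The new ingredient is the Lie algebra $\el$, whose
relations cut out exactly the required function space in every symmetrizable
type.

Theorem \ref{thm:strict} cannot be strengthened to unimodality, as we show in
\S\ref{sec:unimodal}. For indivisible $\alpha$ the upper half of the coefficients
is monotone, by the Lefschetz inequalities of \cite{HRV}. We have not been able
to prove this for divisible $\alpha$. We do not consider quivers with loops.

Section \ref{sec:formula} contains the proof of \eqref{eq:main} and of
positivity, and Section \ref{sec:constant} treats the constant term. The
remaining assertions are proved in Section \ref{sec:ineq}. A lemma on symmetric
polynomials which is needed there has been placed in an appendix.

\section{Proof of \eqref{eq:main} and of positivity}\label{sec:formula}
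\subsection{Notations and constructions}
For a bigraded space $E=\bigoplus E_{\alpha,n}$ we write
$\ch E=\sum\dim E_{\alpha,n}\,q^nX^\alpha$. All duals are graded duals. We put
$\Exp(f)=\exp\sum_{n\ge1}f(q^n,X^n)/n$.

For partitions $\lambda,\mu$ put
$\langle\lambda,\mu\rangle=\sum_{a,b}\min(\lambda_a,\mu_b)$, and let
$n_k(\lambda)$ be the number of parts of $\lambda$ equal to $k$. A
\emph{multipartition} of $\alpha$ is a family $\pi=(\pi^i)_{i\in I}$ where $\pi^i$
is a partition of $\alpha_i$. We write $|\pi|=\alpha$ and
\[
\chi(\pi)=\tfrac12\sum_{i,j}d_ic_{ij}\langle\pi^i,\pi^j\rangle .
\]
We order the multipartitions of $\alpha$ by comparing lexicographically the
first components at which they differ.

Our variables have \emph{colours} in $I$, and a variable of colour $i$ has degree
$d_i$. Let $\Lambda_\alpha$ be the ring of complex polynomials in $\alpha_i$
variables of each colour $i$ which are symmetric in the variables of each colour.
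Put
\[
\omega_{ii}(x,y)=(x-y)^2,\qquad \omega_{ij}(x,y)=\zeta_{ij}(x,y)^{-1}\quad(i\ne j).
\]
If $x,y$ have colours $i,j$ we abbreviate $\omega_{ij}(x,y)$ to $\omega(x,y)$.
Then $\omega(x,y)=\omega(y,x)$ is homogeneous of degree $d_ic_{ij}$. The
polynomial $\zeta_{ij}(x,y)$ has degree $-c_{ij}$ in $x$, with leading coefficient
$\pm1$, and each of its irreducible factors involves both variables.

We will need Newton's interpolation formula. For $\zeta=\zeta_{ij}$ it reads
\begin{equation}\label{eq:newton}
\frac{\zeta(x,y)}{(x-t_1)\cdots(x-t_k)}=\zeta^{(k+1)}(t_1,\dots,t_k,x;y)
+\sum_{s=1}^k\frac{\zeta^{(s)}(t_1,\dots,t_s;y)}{(x-t_s)\cdots(x-t_k)} .
\end{equation}
By \eqref{eq:R1} the series $\ad e_i(t_1)\cdots\ad e_i(t_k)\,e_j(y)$ is symmetric
in the $t_a$. Hence \eqref{eq:R2} implies
\begin{equation}\label{eq:R2s}
\zeta^{(s)}_{ij}(t_1,\dots,t_s;y)\,\ad e_i(t_1)\cdots\ad e_i(t_k)\,e_j(y)=0
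\qquad(1\le s\le k).
\end{equation}

\subsection{Reformulation of the counting problem}\label{sec:count}
Define
\begin{equation}\label{eq:hua}
H(q,X)=\sum_\pi
\frac{q^{-\chi(\pi)}X^{|\pi|}}
{\prod_{i}\prod_{k\ge1}\prod_{s=1}^{n_k(\pi^i)}(1-q^{-sd_i})}\in\QQ(q)[[X]],
\end{equation}
where $\pi$ runs through all multipartitions. The next statement and its proof
are those of Hua \cite{Hua}, written out for species.
\begin{propositions}\label{prop:hua}
For every species of type $(C,d)$ over $\FF_q$ we have
\[
H(q,X)=\exp\sum_{\alpha\ne0}\ \sum_{V\in\Ind(\alpha)}\ \sum_{n\ge1}
\frac{X^{n\alpha}}{n(\kappa(V)^n-1)} .
\]
\end{propositions}
\begin{proof}
Let $\Nil V$ be the set of nilpotent endomorphisms of $V$. We show that both
sides are equal to $\sum_V|\Nil V|\,|\Aut V|^{-1}X^{\udim V}$, where $V$ runs
through all isomorphism classes.

Write $V=\bigoplus_aV_a^{n_a}$ with the $V_a$ indecomposable and pairwise
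non-isomorphic. Then $\End V/\rad\End V$ is the product of the algebras of
$n_a\times n_a$-matrices over the fields with $\kappa(V_a)$ elements. Nilpotence
and invertibility can be tested in this quotient. There are $\kappa^{n^2-n}$
nilpotent $n\times n$-matrices over $\FF_\kappa$, and by Euler's identity
\[
\sum_{n\ge0}\frac{\kappa^{n^2-n}}{|\Gl_n(\FF_\kappa)|}T^n
=\prod_{s\ge1}(1-\kappa^{-s}T)^{-1}=\exp\sum_{n\ge1}\frac{T^n}{n(\kappa^n-1)} .
\]
Taking the product over all indecomposables gives the right hand side.

Alternatively, fix the spaces $V_i$ and sum first over the conjugacy classes of
tuples of nilpotent $K_i$-linear operators on them. These are indexed by
multipartitions $\pi$. The centralizer of the $i$-th operator in
$\Gl_{K_i}(V_i)$ has order
\[
q^{d_i\langle\pi^i,\pi^i\rangle}\prod_k\prod_{s=1}^{n_k(\pi^i)}(1-q^{-sd_i}).
\]
As a $K_j[t]$-module, $T_{ji}\otimes_{K_i}V_i$ is a sum of $\dim_{K_j}T_{ji}$
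modules of type $\pi^i$. So the number of maps $T_{ji}\otimes_{K_i}V_i\to V_j$
commuting with the operators is $q$ to the power
$\langle\pi^i,\pi^j\rangle\dim_{\FF_q}T_{ji}$. This gives \eqref{eq:hua}.
\end{proof}
Thus \eqref{eq:defb} holds for the rational functions defined by
\begin{equation}\label{eq:Hb}
H(q,X)=\Exp\sum_{\alpha\ne0}\frac{b_\alpha(q)}{q^r-1}X^\alpha .
\end{equation}
They are unique because species of type $(C,d)$ exist over every $\FF_q$. For a
quiver, the indecomposables with $\kappa(V)=q^s$ correspond to the Frobenius
orbits of length $s$ on the indecomposables over $\overline{\FF}_q$. Hence the
right hand side of \eqref{eq:defb} equals
$\sum_{n\mid\alpha}a_{\alpha/n}(q^n)/(n(q^n-1))$, and $b_\alpha=a_\alpha$.

\subsection{Freeness}
For $j\in I$ and $s\ge1$ let $D_{j,s}$ be the derivation of $\el$ with
$D_{j,s}e_{i,n}=\delta_{ij}e_{i,n+s}$. Let $\tau$ be the automorphism
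$e_{i,n}\mapsto e_{i,n+r/d_i}$. These exist because they multiply the left hand
sides of \eqref{eq:R1} and \eqref{eq:R2} by polynomials, and $\tau^{-1}$ multiplies
them by Laurent monomials.

Call $(j,s)$ \emph{admissible} for $\alpha$ if $\alpha_j>0$ and
$\eta_1^s+\dots+\eta_{\alpha_j}^s\ne0$ for all $(r/d_j)$-th roots of unity
$\eta_1,\dots,\eta_{\alpha_j}$. For example $(j,r/d_j)$ is admissible whenever
$\alpha_j>0$.
\begin{lemmas}\label{lem:free}
Let $(j,s)$ be admissible for $\alpha$ and put $D=D_{j,s}$. Then $D$ is bijective
on $\el_\alpha$, the $\CC[D]$-module $\el^+_\alpha$ is free of finite rank, and
$\el_\alpha=\bigcup_nD^{-n}\el^+_\alpha$.
\end{lemmas}
\begin{proof}
For a sequence $(i_1,\dots,i_h)$ with $\sum_a\epsilon_{i_a}=\alpha$ put
\[
B=\ad e_{i_1}(x_1)\cdots\ad e_{i_{h-1}}(x_{h-1})\,e_{i_h}(x_h),
\qquad u_a=x_a^{r/d_{i_a}} .
\]
Let $J\subset\CC[x_1,\dots,x_h]$ be the ideal generated by the $u_a-u_b$. We claim
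that some power $J^N$ annihilates $B$. By \eqref{eq:R1} and the case $k=1$ of
\eqref{eq:R2}, a power of $u_1-u_b$ kills $[e_{i_1}(x_1),e_{i_b}(x_b)]$. So by the
Leibniz rule a power of $\prod_{b\ge2}(u_1-u_b)$ kills $B$. By induction on $h$,
so does a power of $u_a-u_b$ for all $a,b\ge2$. Hence the radical of the
annihilator of $B$ contains $J$, which proves the claim.

Put $S=\CC[x_1,\dots,x_h]/J^N$ and $S'=S[(x_1\cdots x_h)^{-1}]$. Sending $g$ to the
coefficient of $(x_1\cdots x_h)^{-1}$ in $gB$ defines a degree preserving map
$S'\to\el_\alpha$. It takes $x_1^{n_1}\cdots x_h^{n_h}$ to the iterated bracket of
the $e_{i_a,n_a}$, and it transforms multiplication by $w=\sum_{i_a=j}x_a^s$ into
$D$. As the sequence varies, the images of the $S'$ span $\el_\alpha$ and those of
the $S$ span $\el^+_\alpha$.

At a zero of $J$ the $x_a$ are either all zero or all non-zero. By admissibility
the origin is the only zero of $J$ at which $w$ vanishes. Hence $S$ is a finite
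$\CC[w]$-module and $S'=S[w^{-1}]$. It follows that $\el^+_\alpha$ is finitely
generated over $\CC[D]$, that $D$ is surjective on $\el_\alpha$, that every element
of $\el_\alpha$ is sent into $\el^+_\alpha$ by a power of $D$, and that the spaces
$\el_{\alpha,n}$ are finite dimensional. The automorphism $\tau$ shows that their
dimension is periodic in $n$. A surjective operator of positive degree on such a
graded space is bijective. Thus $\el^+_\alpha$ is torsion free over $\CC[D]$, and
hence free.
\end{proof}
Put $P_\alpha(q)=\sum_n\dim\el^+_{\alpha,n}q^n$. By the lemma this is a rational
function, and
\begin{equation}\label{eq:pos}
(1-q^{sd_j})P_\alpha(q)\in\NN[q]\qquad\text{if $(j,s)$ is admissible for $\alpha$.}
\end{equation}
The lemma also shows that the Hilbert series of $\el_\alpha/\el^+_\alpha$ is this
polynomial times $\sum_{n\ge1}q^{-nsd_j}$. In other words it is the expansion of
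$-P_\alpha(q)$ in powers of $q^{-1}$.

\subsection{The vacuum module}
Let $M=U(\el)/U(\el)\el^+$ and let $v\in M$ be the class of $1$. By the PBW-theorem
$M$ is isomorphic to the symmetric algebra of $\el/\el^+$ as a bigraded space.
Therefore
\begin{equation}\label{eq:pbw}
\ch M=\Exp\Bigl(-\sum_{\alpha\ne0}P_\alpha(q)X^\alpha\Bigr)
\quad\text{in }\ZZ((q^{-1}))[[X]].
\end{equation}
In particular the degrees occurring in $M_\alpha$ are bounded above. So each
element of $M$ is killed by $e_{i,n}$ for $n\gg0$.

Fix $\alpha$, and enumerate the variables of $\Lambda_\alpha$ as $x_1,\dots,x_h$,
with colours $i_1,\dots,i_h$. Let $Z$ be the product of the
$\zeta_{i_ai_b}(x_a,x_b)$ over all $a<b$ with $i_a\ne i_b$. For $\phi\in M_\alpha^*$
consider
\begin{equation}\label{eq:corr}
\phi\bigl(e_{i_1}(x_1)\cdots e_{i_h}(x_h)v\bigr)\in\CC((x_1))\cdots((x_h)),
\end{equation}
and let $G_\phi$ be its product with $Z$. By \eqref{eq:R1} and the case $k=1$ of
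\eqref{eq:R2}, $G_\phi$ does not depend on the enumeration. Any variable may be
put last, so $G_\phi$ has no negative exponents. It is also a finite sum of
homogeneous series. Hence $G_\phi\in\Lambda_\alpha$, and \eqref{eq:corr} is the
expansion of the rational function $F_\phi=G_\phi/Z$.

The map $\phi\mapsto F_\phi$ is therefore injective. Let $\Fscr$ be its image. If
$\phi\in M_{\alpha,n}^*$, then $F_\phi$ is homogeneous of degree
\begin{equation}\label{eq:deg}
-n-\sum_id_i\alpha_i .
\end{equation}
The next lemma is where the relations \eqref{eq:R2} with $k>1$ are used.
\begin{lemmas}\label{lem:wheel}
Let $y$ be a variable of colour $j\ne i$. If $k\ge1$ of the variables of colour
$i$ are set equal to $x$, then $G_\phi$ becomes divisible by
$\zeta_{ij}(x,y)^{k-1}$.
\end{lemmas}
\begin{proof}
Write $e_i(x)=e^+(x)+e^-(x)$, where $e^+(x)=\sum_{n\ge0}e_{i,n}x^{-n-1}$. Expand
\eqref{eq:newton} in powers of $x^{-1}$, multiply by
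$\ad e_i(t_1)\cdots\ad e_i(t_k)\,e_j(y)$, and take the coefficient of
$(t_1\cdots t_k)^{-1}$. On the left we get $\zeta_{ij}(x,y)(\ad e^+(x))^ke_j(y)$. On
the right only the first term survives, by \eqref{eq:R2s}. So this expression is a
polynomial in $x$, for every $k\geq0$.

Since the $e_{i,n}$ commute and $e^+(x)v=0$, we have
\[
e_i(x)^ke_j(y)v=\sum_{s=0}^k\binom ks e^-(x)^{k-s}
\bigl((\ad e^+(x))^se_j(y)\bigr)v .
\]
The left hand side is well defined because the $e_{i,n}$ commute and every vector
is killed by those with $n\gg0$. It has no negative powers of $y$. We conclude that
\[
\zeta_{ij}(x,y)\,e_i(x)^ke_j(y)v\in M[[x,y]].
\]

Now compute $G_\phi$ with an enumeration which ends with the $k$ chosen variables,
followed by $y$. After the substitution $Z$ is divisible by $\zeta_{ij}(x,y)^k$. So
the coefficient of each monomial in the remaining variables is a polynomial in
$x,y$ which is divisible by $\zeta_{ij}(x,y)^{k-1}$ in $\CC[[x,y]]$. As
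$\zeta_{ij}$ is homogeneous, it is then divisible in $\CC[x,y]$.
\end{proof}
Let $\pi$ be a multipartition of $\alpha$. Divide the variables of colour $i$ into
\emph{clusters} of sizes $\pi^i_1,\pi^i_2,\dots$. Let $\rho_\pi$ be the substitution
which replaces all variables in the $a$-th cluster by one variable $y_{i,a}$ of
colour $i$. Since $\rho_\pi(Z)\ne0$, it is defined on $\Fscr$. Put
\begin{align*}
\Fscr_\pi&=\{F\in\Fscr\mid\rho_\mu(F)=0\text{ for all }\mu>\pi\},\\
\Delta_\pi&=\prod\omega(y_{i,a},y_{j,b})^{\min(\pi^i_a,\pi^j_b)},
\end{align*}
where the product is over unordered pairs of distinct clusters. Let $\Lambda_\pi$
be the ring of polynomials in the $y_{i,a}$ which are invariant under
permutations of clusters of equal colour and size.
\begin{lemmas}\label{lem:upper}
$\rho_\pi(\Fscr_\pi)\subset\Delta_\pi\Lambda_\pi$.
\end{lemmas}
\begin{proof}
Let $F=G/Z\in\Fscr_\pi$. Consider two clusters, of sizes $k\ge l$, with new
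variables $y,y'$. Substitute in all clusters except the second, and call the
variables of the second $t_1,\dots,t_l$. Let $G'$ be the polynomial obtained
from $G$.

Suppose that the colours $i,j$ of the two clusters differ. By Lemma
\ref{lem:wheel}, $G'$ is divisible by the pairwise coprime polynomials
$\zeta_{ij}(y,t_c)^{k-1}$. So $\rho_\pi(G)$ is divisible by
$\zeta_{ij}(y,y')^{kl-l}$. The corresponding factor of $\rho_\pi(Z)$ is
$\zeta_{ij}(y,y')^{kl}$.

Suppose that the colours agree. Putting $t_1=y$ in $G'$ gives $\rho_\mu(G)$, where
$\mu$ arises from $\pi$ by replacing the parts $k,l$ by $k+1,1,\dots,1$. Since
$\mu>\pi$, the result is zero. Differentiate this identity with respect to $y$. By
the symmetry of $G$ in the $k+1$ variables involved, $\partial G'/\partial t_1$
also vanishes at $t_1=y$. Thus $G'$ is divisible by $\prod_c(y-t_c)^2$, and
$\rho_\pi(G)$ is divisible by $(y-y')^{2l}$.

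The divisors belonging to different pairs of clusters are coprime. Hence
$\rho_\pi(F)/\Delta_\pi$ is a polynomial. It is invariant because $\rho_\pi(F)$ and
$\Delta_\pi$ are.
\end{proof}

\subsection{A representation on symmetric polynomials}
To prove the reverse inclusion we construct $\el$-modules. Put
$W=\bigoplus_\beta\Lambda_\beta^*$. For $\lambda\in\Lambda_\beta^*$ and
$f\in\Lambda_{\beta+\epsilon_i}$ define
\begin{equation}\label{eq:action}
(e_i(x)\lambda)(f)=\lambda\Bigl(f(x,\mathbf z)\prod_{z\in\mathbf z}\omega(x,z)\Bigr).
\end{equation}
Here $x$ has colour $i$, $\mathbf z$ is the set of variables of $\Lambda_\beta$, and
$\omega(x,z)$ is expanded in non-negative powers of $z$. The right hand side is a
Laurent polynomial in $x$.
\begin{lemmas}
Formula \eqref{eq:action} makes $W$ into an $\el$-module. The element
$w_0=1\in\Lambda_0^*$ is killed by $\el^+$.
\end{lemmas}
\begin{proof}
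Iterating \eqref{eq:action} gives
\begin{multline}\label{eq:iter}
(e_{i_1}(x_1)\cdots e_{i_h}(x_h)\lambda)(f)\\
=\lambda\Bigl(f(x_1,\dots,x_h,\mathbf z)\prod_{a,z}\omega(x_a,z)\Bigr)
\prod_{a<b}\omega(x_a,x_b),
\end{multline}
with $\omega(x_a,x_b)$ expanded in non-negative powers of $x_b$. The first factor
is a Laurent polynomial which does not depend on the order of the operators. This
proves \eqref{eq:R1}. It also shows that each matrix coefficient of
$\ad e_i(x_1)\cdots\ad e_i(x_k)\,e_j(y)$ is a Laurent polynomial times
\[
\prod_{a<b}(x_a-x_b)^2\prod_a\theta(x_a,y),
\]
where $\theta(x,y)$ is the difference between the two expansions of
$\zeta_{ij}(x,y)^{-1}$. This series is a product of the polynomial
$\prod_{a<b}(x_a-x_b)^2$ with a series killed by every $\zeta_{ij}(x_a,y)$. By its
definition, $\zeta^{(k)}_{ij}$ times $\prod_{a<b}(x_a-x_b)$ lies in the ideal
generated by the $\zeta_{ij}(x_a,y)$. This proves \eqref{eq:R2}. Finally
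$(e_i(x)w_0)(f)=f(x)$ has no negative powers of $x$.
\end{proof}
So for every $N$ there is a map of $\el$-modules $M\to W^{\otimes N}$ sending $v$ to
$w_0^{\otimes N}$.
\begin{lemmas}\label{lem:lower}
We have $\rho_\pi(\Fscr_\pi)=\Delta_\pi\Lambda_\pi$. More precisely, this space is
spanned by elements $\rho_\pi(F_\phi)$ such that $F_\phi\in\Fscr_\pi$ and $\phi$
factors through some $W^{\otimes N}$.
\end{lemmas}
\begin{proof}
Let $N$ be the largest part occurring in $\pi$. For $1\le s\le N$ put
$\beta^s_i=\#\{a\mid\pi^i_a\ge s\}$, and choose $f_s\in\Lambda_{\beta^s}$. Then
$f_1\otimes\dots\otimes f_N$ is a functional on $W^{\otimes N}$. By \eqref{eq:iter}
its pullback $\phi$ to $M_\alpha$ satisfies
\[
F_\phi=\sum_{(A_1,\dots,A_N)}\ \prod_{s=1}^N
\Bigl(f_s(A_s)\prod_{\{x,x'\}\subset A_s}\omega(x,x')\Bigr).
\]
The sum is over all decompositions of the set of variables into subsets $A_s$
having $\beta^s_i$ elements of colour $i$.

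A term is killed by $\rho_\mu$ unless every $A_s$ meets every cluster of $\mu$ in
at most one element. If it is not killed, then counting the variables in the first
$c$ clusters of colour $i$ gives
\[
\mu^i_1+\dots+\mu^i_c\le\sum_s\min(c,\beta^s_i)=\pi^i_1+\dots+\pi^i_c
\]
for all $i,c$. This implies $\mu\le\pi$, so $F_\phi\in\Fscr_\pi$. For $\mu=\pi$ all
these inequalities are equalities, and this forces $A_s$ to meet exactly the
clusters of size at least $s$. All surviving terms then have the same image, and
$\rho_\pi(F_\phi)$ is a positive integer times
\[
\Delta_\pi\prod_sf_s(\{y_{i,a}\mid\pi^i_a\ge s\}).
\]
The products of the $f_s$ which occur here span a subalgebra of $\Lambda_\pi$. It
contains the power sums of the $y_{i,a}$ with $i$ fixed and $\pi^i_a\ge s$. Taking
differences, it contains those with $\pi^i_a=s$, and these generate $\Lambda_\pi$.
Together with Lemma \ref{lem:upper} this finishes the proof.
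\end{proof}

\subsection{End of proof}
The $\Fscr_\pi$ form an increasing filtration of $\Fscr$ whose last term is
$\Fscr$. The kernel of $\rho_\pi$ on $\Fscr_\pi$ is the preceding term. For the
smallest $\pi$ it is zero, since then $\rho_\pi$ only renames the variables. By
Lemma \ref{lem:lower} the associated graded space is
$\bigoplus_\pi\Delta_\pi\Lambda_\pi$.

The degree of $\Delta_\pi$ is $\chi(\pi)-\sum_id_i\alpha_i$. By \eqref{eq:deg}, a
homogeneous element $f\Delta_\pi$ therefore corresponds to $n=-\chi(\pi)-\deg f$.
The Hilbert series of $\Lambda_\pi$ in the variable $q^{-1}$ is the inverse of the
denominator in \eqref{eq:hua}. Hence
\[
\ch M=H(q,X).
\]
Comparing \eqref{eq:pbw} with \eqref{eq:Hb} we find
$b_\alpha(q)=(1-q^r)P_\alpha(q)$, which is \eqref{eq:main}. Applying
\eqref{eq:pos} with $s=r/d_j$ gives $b_\alpha(q)\in\NN[q]$. The exponent $r$ is
the smallest one which works for all $\alpha$, since
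$P_{\epsilon_i}=1/(1-q^{d_i})$.

The proof has the following by-product. For quivers it is an algebraic
counterpart of the main result of \cite{DH}.
\begin{corollarys}\label{cor:embed}
The map $\el/\el^+\to W$, $\xi\mapsto\xi w_0$, is an injective map of
$\el^+$-modules.
\end{corollarys}
\begin{proof}
It is $\el^+$-linear because $\el^+w_0=0$. If $\xi w_0=0$, then $\xi$ kills
$w_0^{\otimes N}$ for all $N$. By Lemma \ref{lem:lower} and induction along the
filtration, $M_\alpha^*$ is spanned by functionals which factor through the
$W^{\otimes N}$. So $\xi v=0$, and the PBW-theorem gives $\xi\in\el^+$.
\end{proof}

\section{Proof of Conjecture B for $b_\alpha$}\label{sec:constant}
Let $\g'$ be the derived algebra of $\g$, with Chevalley generators $e_i,f_i,h_i$,
and let $\n$ be the subalgebra generated by the $e_i$. By the Gabber-Kac theorem
\cite[Theorem 9.11]{KacBook}, $\g'$ is presented by the Chevalley and Serre
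relations, and $\n$ by the Serre relations.

The degree zero part $\el^+_0$ of $\el^+$ is generated by the $e_{i,0}$. They
satisfy the Serre relations, by the case $k=1-c_{ij}$ of \eqref{eq:R2}. So
$e_i\mapsto e_{i,0}$ defines a graded surjection $\n\to\el^+_0$. In view of
\eqref{eq:main}, the following result completes the proof of Theorem
\ref{thm:main}(1).
\begin{proposition}
The map $\n\to\el^+_0$ is an isomorphism.
\end{proposition}
\begin{proof}
We use an unfolding of $C$ of the kind considered in \cite{Hubery}. Let
$\tilde I$ be the set of pairs $(i,u)$ with $u\in\CC$ and $u^{r/d_i}=1$. Define a
symmetric generalized Cartan matrix $\tilde C$ on $\tilde I$ by
\[
\tilde c_{(i,u),(j,u')}=
\begin{cases}
2&\text{if $(i,u)=(j,u')$,}\\
-m_{ij}&\text{if $i\ne j$ and $u^{l_{ij}/d_i}=u'^{\,l_{ij}/d_j}$,}\\
0&\text{otherwise.}
\end{cases}
\]
For $i\neq j$ and $(j,u')\in\tilde I$, all roots of $\zeta_{ij}(x,u')$ are
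$(r/d_i)$-th roots of unity. Hence
\begin{equation}\label{eq:factor}
\zeta_{ij}(x,u')=\pm\prod_u(x-u)^{-\tilde c_{(i,u),(j,u')}},\qquad
\sum_u\tilde c_{(i,u),(j,u')}=c_{ij}.
\end{equation}
Let $\tilde\g$ be the Kac-Moody algebra of $\tilde C$, with Chevalley generators
$\tilde e_{i,u},\tilde f_{i,u},\tilde h_{i,u}$.

We claim that $e_{i,n}\mapsto\sum_uu^n\tilde e_{i,u}$ defines a homomorphism
$\el\to\tilde\g$. The $\tilde e_{i,u}$ with fixed $i$ commute, so \eqref{eq:R1}
holds. Each coefficient of the left hand side of \eqref{eq:R2} is sent to a linear
combination of elements
\[
\zeta^{(k)}_{ij}(u_1,\dots,u_k;u')\,
\ad\tilde e_{i,u_1}\cdots\ad\tilde e_{i,u_k}\,\tilde e_{j,u'} .
\]
If the bracket is non-zero, then by the Serre relations each $u$ occurs at most
$-\tilde c_{(i,u),(j,u')}$ times among the $u_a$. By \eqref{eq:factor},
$\prod_a(x-u_a)$ then divides $\zeta_{ij}(x,u')$. By \eqref{eq:newton} the scalar
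$\zeta^{(k)}_{ij}(u_1,\dots,u_k;u')$ is the coefficient of $x^{k-1}$ in the
remainder of this division, so it is zero. This proves the claim.

The composite $\n\to\el\to\tilde\g$ sends $e_i$ to $e_i'=\sum_u\tilde e_{i,u}$. Put
$f'_i=\sum_u\tilde f_{i,u}$ and $h'_i=\sum_u\tilde h_{i,u}$. By \eqref{eq:factor}
the elements $e'_i,f'_i,h'_i$ satisfy the Chevalley relations for $C$. The $e'_i$
satisfy the Serre relations, and by the Chevalley involution so do the $f'_i$.
Thus the composite extends to a homomorphism $\psi:\g'\to\tilde\g$.

It remains to see that $\psi$ is injective on each positive root space. Suppose
that $0\ne\xi\in\g_\alpha$ and $\psi(\xi)=0$, with $\alpha$ of minimal height. As
$e_i'\ne0$, the root $\alpha$ is not simple. By minimality $[f_i,\xi]=0$ for all
$i$. Then $\xi=0$ by \cite[Lemma 1.5]{KacBook}, which is a contradiction.
\end{proof}

\section{Proof of the remaining assertions}\label{sec:ineq}
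\subsection{The inequalities}
\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Put $n=-\sum_jc_{ij}\alpha_j$, so that $0\le k<n$. We first show that
$e_{i,k}:\Lambda_\alpha^*\to\Lambda^*_{\alpha+\epsilon_i}$ is injective. Let
$z_1,\dots,z_{\alpha_i}$ be the variables of colour $i$ in $\Lambda_\alpha$. Let $R$
be the ring of symmetric polynomials in the variables of the other colours, and
$R_+$ its ideal of elements without constant term. In \eqref{eq:action} we have
\[
\prod_{z\in\mathbf z}\omega(x,z)=\pm x^{-n}\,g(x)\prod_b(1-z_b/x)^2,
\qquad g(x)\in1+x^{-1}R_+[[x^{-1}]].
\]
So up to sign $e_{i,k}$ is the transpose of the homogeneous $R$-linear map
$\Lambda_{\alpha+\epsilon_i}\to\Lambda_\alpha$ which sends $f$ to the coefficient
of $x^{n-1-k}$ in $f(x,\mathbf z)\,g(x)\prod_b(1-z_b/x)^2$. Modulo $R_+$ this map is
surjective, by Lemma \ref{lem:FK}. By the graded Nakayama lemma it is surjective,
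and so $e_{i,k}$ is injective.

By Corollary \ref{cor:embed} it follows that
\[
\ad e_{i,k}:\el_\alpha/\el^+_\alpha\longrightarrow
\el_{\alpha+\epsilon_i}/\el^+_{\alpha+\epsilon_i}
\]
is injective. Since $n>0$ there is a $j\ne i$ with $\alpha_j>0$. The derivation
$D=D_{j,r/d_j}$ kills $e_{i,k}$, so it commutes with $\ad e_{i,k}$. By Lemma
\ref{lem:free} and \eqref{eq:main}, the kernels of $D$ on the two quotients have
Hilbert series $q^{-r}b_\alpha(q)$ and $q^{-r}b_{\alpha+\epsilon_i}(q)$. The map
$\ad e_{i,k}$ embeds the first kernel in the second and has degree $kd_i$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $\el'$ and $\zeta'_{ij}$ belong to $(C',d)$. Then $\zeta_{ij}$ divides
$\zeta'_{ij}$. By the Leibniz rule for divided differences, the $k$-th divided
difference of $\zeta'_{ij}$ lies in the ideal generated by the
$\zeta^{(s)}_{ij}(x_1,\dots,x_s;y)$ with $s\le k$. By \eqref{eq:R2s} the relations
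of $\el'$ therefore hold in $\el$. We obtain a graded surjection
$(\el')^+_\alpha\to\el^+_\alpha$ which commutes with $D=D_{j,r/d_j}$. If
$\alpha_j>0$, the cokernels of $D$ on these two spaces have Hilbert series
$b'_\alpha$ and $b_\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strict}}
We use induction on the height of $\alpha$. For a simple root $a_\alpha=1$, so let
$\alpha$ be non-simple. If $\sum_jc_{ij}\alpha_j>0$ for some $i$, then the
reflection $s_i\alpha$ is a positive root of smaller height. It has the same
polynomial and the same value of $\delta$, and we are done.

So assume that $\sum_jc_{ij}\alpha_j\le0$ for all $i$. Since $\n$ is generated by
the $e_i$, there is an $i$ such that $\beta=\alpha-\epsilon_i$ is a positive root.
Put $n=-\sum_jc_{ij}\beta_j$. Then $n\ge2$ and
$\delta(\alpha)=\delta(\beta)+n-1$. By induction $a_\beta$ has positive
coefficients in all degrees $0,\dots,\delta(\beta)$. By Theorem \ref{thm:main}(2),
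$a_\alpha-q^ka_\beta\in\NN[q]$ for $k=0,\dots,n-1$. Hence $a_\alpha$ has positive
coefficients in all degrees $0,\dots,\delta(\beta)+n-1$. \qed

\subsection{Proof of Theorem \ref{thm:literal}}
Let $V\in\Ind(\alpha)$ and write $\kappa(V)=q^t$. By the Wedderburn-Malcev theorem
$\End V$ contains a field with $q^t$ elements. Each $V_i$ is a vector space over
it, so $t$ divides $d_i\alpha_i$ for all $i$. Hence $t=1$ and $V$ is absolutely
indecomposable. As $\alpha$ is indivisible, \eqref{eq:defb} and \eqref{eq:main} give
\[
|\Ind(\alpha)|=\frac{q-1}{q^r-1}\,b_\alpha(q)=(1-q)P_\alpha(q).
\]
Choose $j$ such that $p$ does not divide $d_j\alpha_j$. Then $d_j=1$. A sum of
$\alpha_j$ roots of unity of $p$-power order is congruent to $\alpha_j$ modulo a
prime ideal above $p$, so it is non-zero. Thus $(j,1)$ is admissible for $\alpha$,
and $(1-q)P_\alpha(q)\in\NN[q]$ by \eqref{eq:pos}. Its constant term is
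$b_\alpha(0)=\dim\g_\alpha$.

For the counterexamples take $I=\{1,2\}$, $T_{12}=0$ and $\alpha=(1,1)$. The
indecomposables are the orbits of $K_1^\times\times K_2^\times$ on the non-zero
maps $T_{21}\to K_2$.

If $r$ is not a prime power, write $r=d_1d_2$ with $d_1,d_2>1$ coprime, and let
$T_{21}=\FF_{q^r}$. All stabilizers equal $\FF_q^\times$, so the number of
absolutely indecomposables is
\[
\frac{(q^r-1)(q-1)}{(q^{d_1}-1)(q^{d_2}-1)}=1-q+O(q^2).
\]

For arbitrary $r>1$ let $d_1=d_2=r$. Let $T_{21}$ be the direct sum of $\FF_{q^r}$
and of the same bimodule with one action twisted by the Frobenius of $\FF_q$. A
non-zero map has endomorphism ring $\FF_q$ if both of its components are non-zero,
and $\FF_{q^r}$ otherwise. So there are $q-1$ absolutely indecomposables. \qed

\subsection{Failure of unimodality}\label{sec:unimodal}
Let $Q$ have two vertices joined by $m$ arrows. Put $t=q^{-1}$, $u=1/(1-t)$ and
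$w=u/(1-t^2)$. The coefficients of \eqref{eq:hua} are symmetric in the two
vertices, and
\begin{gather*}
H_{(1,0)}=tu,\qquad H_{(2,0)}=t^2w,\qquad H_{(1,1)}=t^{2-m}u^2,\\
H_{(2,1)}=t^{5-2m}uw+t^{3-m}u^2,\qquad
H_{(2,2)}=t^{8-4m}w^2+2t^{6-2m}uw+t^{4-2m}u^2 .
\end{gather*}
Solving \eqref{eq:Hb} we find
\[
t^{4m-7}a_{(2,2)}(t^{-1})=
\frac{1-t^{2m-2}(3+2t+t^2)+2t^{3m-3}(1+t)^2-t^{4m-3}(2+t)}{(1-t)(1-t^2)^2}.
\]
For $m=7$ the coefficients of $q^7,q^8,q^9$ in $a_{(2,2)}(q)$ are $24,23,25$. So the
positive sequence in Theorem \ref{thm:strict} need not be unimodal.

\appendix
\section{A surjectivity lemma}
In \S4.1 we have used the following consequence of the vertex operator
construction of the basic representation of $\widehat{\mathfrak{sl}}_2$.
\begin{lemma}\label{lem:FK}
Let $N,n\ge0$. Send a symmetric polynomial $f$ in $N+1$ variables to the
coefficient of $x^n$ in
\[
f(x,z_1,\dots,z_N)\prod_{b=1}^N(1-z_b/x)^2 .
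\]
This map is onto the symmetric polynomials in $z_1,\dots,z_N$.
\end{lemma}
\begin{proof}
On $S=\CC[p_1,p_2,\dots]$ consider the operator
\[
Y(z)=\exp\Bigl(-2\sum_{s\ge1}\frac{p_sz^s}{s}\Bigr)
\exp\Bigl(\sum_{s\ge1}z^{-s}\frac{\partial}{\partial p_s}\Bigr).
\]
Sending the $p_s$ to power sums defines surjections from $S$ onto the symmetric
polynomials in $N+1$ and in $N$ variables. They transform the coefficient of
$z^{-n}$ in $Y(z)$ into the map of the lemma. So it is enough to show that this
coefficient is surjective on $S$.

The theorem of Frenkel and Kac \cite{FK} (see also
\cite[Theorem 14.8]{KacBook}) says that $\bigoplus_{a\in\ZZ}S\gamma^a$ is an
integrable $\widehat{\mathfrak{sl}}_2$-module of level one, in which $h\otimes1$
acts on $S\gamma^a$ as $2a$, and $\sum_k(e\otimes t^k)z^{-k-1}$ acts on
$S\gamma^a$ as $\pm z^{2a}Y(z)\gamma$. The operators $e\otimes t^k$,
$f\otimes t^{-k}$ and $h\otimes1+k$ form an $\mathfrak{sl}_2$-triple which acts
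locally finitely. Its weight spaces of weights $k$ and $k+2$ are $S$ and
$S\gamma$. Therefore $e\otimes t^k$ maps $S$ onto $S\gamma$ when $k\ge-1$. Taking
$k=n-1$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BS} T. Bozec and O. Schiffmann, \emph{Counting absolutely cuspidals for
quivers}, Math. Z. \textbf{292} (2019), 133--149.

\bibitem{CP} V. Chari and A. Pressley, \emph{Weyl modules for classical and
quantum affine algebras}, Represent. Theory \textbf{5} (2001), 191--223.

\bibitem{CBVdB} W. Crawley-Boevey and M. Van den Bergh, \emph{Absolutely
indecomposable representations and Kac-Moody Lie algebras}, with an appendix by
H. Nakajima, Invent. Math. \textbf{155} (2004), 537--559.

\bibitem{DH} B. Davison and L. Hennecart, \emph{Tautological generation of
preprojective BPS cohomology}, arXiv:2611.16036.

\bibitem{DHSM} B. Davison, L. Hennecart and S. Schlegel Mejia, \emph{BPS algebras
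and generalised Kac-Moody algebras from 2-Calabi-Yau categories},
arXiv:2303.12592.

\bibitem{DM} V. Dotsenko and S. Mozgovoy, \emph{DT invariants from vertex
algebras}, arXiv:2108.10338.

\bibitem{Fei} J. Fei, \emph{Arithmetic Kac theory for ramified species},
arXiv:2611.07549.

\bibitem{FS} B. Feigin and A. Stoyanovsky, \emph{Functional models for
representations of current algebras and semi-infinite Schubert cells}, Funct.
Anal. Appl. \textbf{28} (1994), 55--72.

\bibitem{FK} I. Frenkel and V. Kac, \emph{Basic representations of affine Lie
algebras and dual resonance models}, Invent. Math. \textbf{62} (1980), 23--66.

\bibitem{Hausel} T. Hausel, \emph{Kac's conjecture from Nakajima quiver
varieties}, Invent. Math. \textbf{181} (2010), 21--37.

\bibitem{HLRV} T. Hausel, E. Letellier and F. Rodriguez-Villegas,
\emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math.
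(2) \textbf{177} (2013), 1147--1168.

\bibitem{HRV} T. Hausel and F. Rodriguez-Villegas, \emph{Cohomology of large
semiprojective hyperk\"ahler varieties}, Ast\'erisque \textbf{370} (2015),
113--156.

\bibitem{Hua} J. Hua, \emph{Counting representations of quivers over finite
fields}, J. Algebra \textbf{226} (2000), 1011--1033.

\bibitem{Hubery} A. Hubery, \emph{Quiver representations respecting a quiver
automorphism: a generalisation of a theorem of Kac}, J. London Math. Soc. (2)
\textbf{69} (2004), 79--96.

\bibitem{JN} S. Jindal and A. Negu\c t, \emph{The loop-nilpotent cohomological
Hall algebra}, arXiv:2607.23544.

\bibitem{Kac83} V. Kac, \emph{Root systems, representations of quivers and
invariant theory}, Invariant theory (Montecatini, 1982), Lecture Notes in Math.
996, Springer, 1983, 74--108.

\bibitem{KacBook} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition,
Cambridge University Press, 1990.

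\bibitem{MW} D. Muthiah and A. Weekes, \emph{Coulomb branches, quantized zastavas,
Kac polynomials, and shuffle algebras}, arXiv:2607.24711.
\end{thebibliography}
\end{document}
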